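\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\rs}{\hat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\Hp}{\mathbb H^2}
\newcommand{\Ht}{\mathbb H^3}
\newcommand{\dome}{\operatorname{Dome}(\Omega)}
\newcommand{\hm}{\hat\mu}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Sullivan's convex hull theorem with constant 2.758}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Sullivan, every simply connected hyperbolic domain in $\rs$ can be mapped onto the boundary of the convex hull of its complement by a conformally natural quasiconformal map which has identity boundary values and universally bounded dilatation. The best such bound $K_0$ was known to lie between $2.1$ and $7.1695$. We prove that $K_0<2.758$. The proof rests on an area theorem for the support disks of the convex hull, which also yields new bounds on average bending and on the length of the bending lamination.
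\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\rs=\partial\Ht$ be a simply connected hyperbolic domain, and let $\dome$ be the boundary of the convex hull of $\rs-\Omega$ in $\Ht$. In its path metric the dome is a hyperbolic plane. Sullivan \cite{Sul} and Epstein--Marden \cite{EM87} proved that its conformal structure is uniformly close to that of $\Omega$. To be precise, call $f:\Omega\to\dome$ \emph{conformally natural} if $f\circ A=\bar A\circ f$ for every M\"obius transformation $A$ preserving $\Omega$, where $\bar A$ is the isometric extension of $A$ to $\Ht$. Their theorem provides a constant $K$ such that every $\Omega$ admits a conformally natural $K$-quasiconformal map onto its dome which extends continuously by the identity on $\partial\Omega$. We write $K_0$ for the infimum of such constants. It was once conjectured that $K_0=2$, the value for the slit plane, but this is false.

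\begin{theorem}[Epstein--Marden--Markovic \cite{EMM1,EMM2}, Epstein--Markovic \cite{EM05}]
The constant $K_0$ lies between $2.1$ and $13.88$.
\end{theorem}

The lower bound comes from the complement of a logarithmic spiral, and it persists if naturality is dropped. Without naturality, Bishop \cite{Bis} obtained the upper bound $7.82$. The best published upper bound known to us, with or without naturality, is the following. (A poster by the same authors announces $7.12$.)

\begin{theorem}[Bridgeman--Canary--Yarmola \cite{BCY}]
$K_0\le 7.1695$.
\end{theorem}

Our main result removes most of the remaining gap.

\begin{theorem}\label{main}
Every simply connected hyperbolic domain $\Omega\subset\rs$ admits a conformally natural $2.7574$-quasiconformal map $f:\Omega\to\dome$ which extends continuously by the identity on $\partial\Omega$. In particular, $K_0<2.758$.
\end{theorem}

We do not determine $K_0$, and we do not know whether a logarithmic spiral is extremal.

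\medskip\noindent{\em Outline of argument:}
The upper bounds in \cite{EMM2,BCY} come from applying the Schwarz lemma to a family of complex earthquakes. We estimate Dirichlet integrals instead.

The dome is a pleated plane bent along a measured lamination $\mu$ on $\Hp$. As one moves away from a point of the dome, the disks cut off by the support planes sweep out the rest of $\Omega$. Because $\Omega$ is simply connected, no point is swept over twice (Proposition \ref{area}). So the visual area of a hemisphere limits the amount of bending. The first consequence concerns the $L$-roundness $\|\mu\|_L$, the supremum of the bending along open geodesic arcs of length $L$.

\medskip\noindent{\bf Theorem \ref{round}.} {\em For every $L>0$, $\|\mu\|_L\le \pi+\frac{\pi}{2}L$.}\medskip

For small $L$ the bound in \cite[Theorem 3.1]{BCY} is better. For large $L$ ours is within about two percent of optimal, since Epstein and Markovic \cite{EM05} found a spiral whose long range average bending is approximately $0.98\,\pi/2$.

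Combining the area theorem with the divergence theorem, we next bound the integral of a tensor field against the bending measure (Theorem \ref{tensor}). We apply this to a tensor built from a holomorphic quadratic differential. Below, $\hm$ is the product of $\mu$ with length along the leaves, and $N$ is the unit normal to the leaves.

\medskip\noindent{\bf Theorem \ref{carleson}.} {\em There is an explicit constant $C_0\approx1.7571$ such that, if $\Gamma$ is a discrete group preserving $\Omega$ and $q$ is a $\Gamma$-invariant holomorphic quadratic differential on $\Hp$, then
$$\int_{\Hp/\Gamma}\big(\re\sqrt q\,(N)\big)^2\,d\hm\le C_0\int_{\Hp/\Gamma}|q|.$$}

The left side bounds the energy which the horizontal foliation of $q$ gains when it is pulled back to $\Omega$ by the nearest point retraction. The Hamilton--Krushkal theorem and a version of the main inequality of Reich and Strebel \cite{RS} then give $K_0\le 1+C_0$. For closed surfaces, the energy of the retraction was used earlier by Tanigawa \cite{Tan} in her study of grafting.

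\section{Pleated planes and support disks}\label{prelim}

In this section we fix notation and recall the structure of the dome. We refer to Epstein--Marden \cite[Chapters 1 and 3]{EM87}, and to \cite{KT,KP} for the corresponding decomposition of $\Omega$. We assume that $\Omega$ is not a round disk, since otherwise there is nothing to prove. If $\rs-\Omega$ lies in a circle, the dome is as usual the double of the convex hull.

We regard $\Hp$ as the plane in $\Ht$ bounded by the unit circle $\Sp$, and identify it with the unit disk $\D$ by orthogonal projection. Thus a M\"obius transformation $g$ sends $x\in\Hp$ to a point $g(x)\in\rs$, while its extension sends $x$ to $\bar g(x)\in\Ht$.

By a theorem of Thurston, there are a measured lamination $\mu\neq0$ on $\Hp$ and a pleated plane $P_\mu:\Hp\to\dome$, bent along $\mu$, which is an isometry of path metrics. The components of the complement of the support of $\mu$ are the \emph{flats}, and a leaf of positive measure is an \emph{atom}. We write $i(\mu,\alpha)$ for the measure of the set of leaves crossing an arc $\alpha$, and define a measure $\hm$ on $\Hp$ by
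$$\int F\,d\hm=\int\Big(\int_\ell F\,ds\Big)\,d\mu(\ell).$$

Each support plane at $P_\mu(x)$ cuts off a round disk $D\subset\Omega$, called a \emph{support disk at $x$}. To it belongs a M\"obius transformation $g$ such that $g(\D)=D$ and $\bar g=P_\mu$ on the leaf or flat through $x$. If $x$ is not on an atom, there is just one support disk $D_x$, and $P_\mu$ is differentiable at $x$ with the same derivative as $\bar g$. Along an atom $\ell$ the support disks form a pencil of angle $\mu(\{\ell\})\le\pi$.

Every $z\in\Omega$ equals $g(x)$ for exactly one pair consisting of a point $x$ and a support disk at $x$. The \emph{nearest point retraction}, viewed as a map $r:\Omega\to\Hp$, is given by $r(z)=x$. It is $2$-Lipschitz for the Poincar\'e metric on $\Omega$ \cite[Theorem 3.1]{EMM1}.

\subsection{Bending elements}
A \emph{bending element} is a triple $\tau=(\ell_\tau,N_\tau,D_\tau)$, consisting of a leaf, a unit normal field along the leaf, and a support disk along the leaf. Let $g_\tau$ be the associated M\"obius transformation. Let $W_\tau\subset\Hp$ be the open half-plane with boundary $\ell_\tau$ and outward normal $N_\tau$, and let $J_\tau\subset\Sp$ be the open arc bounding the opposite half-plane.

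The set of elements carries a measure $d\tau$ without point masses, given by $\mu$ away from the atoms and by angle on each pencil. Since a leaf has two normal fields, $d\tau$ projects to $2\mu$. We call $\tau$ \emph{regular} unless $D_\tau$ is the support disk of a flat or an extreme member of a pencil. All but countably many elements are regular.

Let $\alpha$ be a compact oriented geodesic arc transverse to $\mu$. The support disks along $\alpha$ form a path $D_t=g_t(\D)$, parameterized by the amount of bending $t\in[0,i(\mu,\alpha)]$. With normals chosen in the direction of $\alpha$, the measure $dt$ corresponds to $d\tau$. The construction of $P_\mu$ as a limit of products of rotations \cite[Chapter 3]{EM87} says that $t\mapsto g_t$ is Lipschitz and that, whenever $t$ corresponds to a regular element $\tau$,
\begin{equation}\label{ode}
g_t^{-1}\frac{dg_t}{dt}\ \text{ is the unit speed rotation about $\ell_\tau$ which pushes $J_\tau$ out of $\overline\D$.}
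\end{equation}
In particular, a point of $g_\tau(J_\tau)$ lies in $D_s$ for all $s$ slightly larger than $t$, and a point of the opposite open arc of $\partial D_\tau$ lies in none of these disks.

We say that $\tau'$ lies \emph{behind} $\tau$ if $\ell_{\tau'}\subset W_\tau$, or if $\ell_{\tau'}=\ell_\tau$ and $D_{\tau'}$ precedes $D_\tau$ when the leaf is crossed in the direction $N_\tau$. The arc $c_\tau=g_\tau(\ell_\tau)$ is a hyperbolic geodesic of $D_\tau$ with both endpoints in $\partial\Omega$. These arcs are arranged in $\Omega$ as the elements are in $\Hp$. That is, $\Omega-c_\tau$ has two components $\Omega_\tau^\pm$; the component $\Omega_\tau^-$ contains $g_\tau(W_\tau)$ and the arcs $c_{\tau'}$ of all elements behind $\tau$; and $\Omega_\tau^+$ contains the other half of $D_\tau$.

\subsection{Group actions}
The group of M\"obius transformations preserving $\Omega$ acts faithfully and properly on $\Hp$ by isometries, and all of the above is equivariant. Let $\Gamma$ be a discrete subgroup, possibly trivial or with torsion.

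Choose a smooth function $\varphi\ge0$ on $\Hp$ with $\sum_{A\in\Gamma}\varphi\circ A=1$, whose support has compact intersection with every closed set that is compact modulo $\Gamma$. The integral over $\Hp/\Gamma$ of an invariant quantity is its integral over $\Hp$ against $\varphi$. If $U$ is an invariant, locally integrable vector field whose support is compact modulo $\Gamma$, then $\int U\cdot\nabla\varphi\,dA=0$. We also fix invariant Lipschitz functions $0\le\chi_n\le1$ increasing to $1$, with supports compact modulo $\Gamma$ and with $|\nabla\chi_n|\le1/n$.

\section{An area theorem for support disks}

In this section we show that the moving circles $\partial D_\tau$ sweep out $\Omega$ without overlap, and we compute the rate at which they do so.

\begin{lemma}\label{separate}
If $\tau'$ lies behind $\tau$, then $D_{\tau'}$ is disjoint from $g_\tau(J_\tau)$.
\end{lemma}

\begin{proof}
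Normalize so that $D_\tau$ is the upper half-plane, $c_\tau$ is the positive imaginary axis and $g_\tau(J_\tau)$ is the positive real axis. Suppose that $D'=D_{\tau'}$ contains a point $\xi>0$. Since $0,\infty\in\partial\Omega$, the disk $D'$ is a convex subset of $\mathbb C$ which omits $0$. Hence its closure contains no negative real number.

Let $Q$ be the closed second quadrant. The set $D'-Q$ is star-shaped about $\xi$ and misses $c_\tau$. The point $\xi\in\Omega$ lies in the closure of the open first quadrant, which is contained in $\Omega_\tau^+$. Therefore $D'-Q\subset\Omega_\tau^+$. As $c_{\tau'}\subset D'\cap\Omega_\tau^-$, we conclude that $c_{\tau'}\subset Q$.

The endpoints of $c_{\tau'}$ are not in $\Omega$, so they are not in the upper half-plane. They are not negative reals either, so they are $0$ and $\infty$. Thus $D'$ is a half-plane bisected by a ray in $Q$. Such a half-plane contains no positive real number, which is a contradiction.
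\end{proof}

For $x\in\Hp$, let $\sigma_x$ be the visual area on $\rs$ seen from $P_\mu(x)$; it has total mass $4\pi$. Fix $o\in\Hp$. Then
$$d\sigma_x(\xi)=p_\xi(x)^2\,d\sigma_o(\xi),$$
where $p_\xi(x)$ is the Poisson kernel of $\Ht$ with pole $\xi$, evaluated at $P_\mu(x)$ and normalized by $p_\xi(o)=1$. The function $\log p_\xi$ is $1$-Lipschitz. If $x$ is not on an atom, its gradient
$$u=u_\xi(x)=\nabla\log p_\xi(x)\in T_x\Hp$$
is the projection to the support plane of the unit vector at $P_\mu(x)$ pointing to $\xi$. As $\xi$ ranges over $\rs-D_x$, this unit vector ranges over a hemisphere. So for any function $\Phi$ on the unit disk of $T_x\Hp$,
\begin{equation}\label{avg}
\int_{\rs-D_x}\Phi(u_\xi(x))\,d\sigma_x(\xi)=2\pi\Avg\Phi(u),
\end{equation}
where $\Avg$ denotes the mean when $u$ is the projection to the equatorial plane of a uniformly distributed point of the unit sphere. By Archimedes' theorem, $u\cdot n$ is uniformly distributed on $[-1,1]$ for every unit vector $n\in T_x\Hp$.

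Let $Z$ be the set of pairs $(\tau,\eta)$ with $\tau$ regular and $\eta\in J_\tau$. Define
$$\Xi:Z\to\Omega,\quad \Xi(\tau,\eta)=g_\tau(\eta),\qquad\text{and}\qquad Z_x=\{(\tau,\eta)\in Z\ |\ x\in W_\tau\}.$$
We always write $\xi=\Xi(\tau,\eta)$. Using countably many transversals, we may divide $Z$ into Borel pieces on which $\Xi$ is the restriction of a Lipschitz map $(t,\eta)\mapsto g_t(\eta)$. Let $m$ be the measure on $Z$ obtained by pulling back $\sigma_o$ by means of the absolute Jacobian of $\Xi$.

\begin{proposition}\label{area}\leavevmode
\begin{enumerate}
\item If $x$ is not on an atom, then $\Xi$ maps $Z_x$ injectively onto a subset of full measure of $\Omega-D_x$, and it carries $p_\xi(x)^2\,dm$ to $d\sigma_x$.
\item Let $y\in\ell_\tau$, and parameterize $J_\tau$ by the angle $\gamma\in(-\frac\pi2,\frac\pi2)$ at $y$ between $N_\tau$ and the ray to $\eta$. Then, along $\{\tau\}\times J_\tau$,
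$$p_\xi(y)^2\,dm=\cos\gamma\;d\gamma\,d\tau.$$
\end{enumerate}
\end{proposition}

\begin{proof}
If $\tau$ is regular and $x\in W_\tau$, then $D_x$ is the disk of an element behind $\tau$. So $\Xi(Z_x)\subset\Omega-D_x$ by Lemma \ref{separate}.

Suppose that two distinct points $(\tau,\eta)$ and $(\tau',\eta')$ of $Z_x$ have the same image $\xi$. Then $\tau\ne\tau'$. Both normals point away from $x$ and leaves do not cross, so one of the two elements, say $\tau'$, lies behind the other. The elements which closely follow $\tau'$ along a transversal still lie behind $\tau$, and by \eqref{ode} their disks contain $\xi$. This contradicts Lemma \ref{separate}.

Now let $\xi\in\Omega-\overline{D_x}$, and assume that $\xi$ lies on none of the countably many circles bounding disks of irregular elements. Follow the support disks $D_s$ along the geodesic from $x$ to $r(\xi)$. One of them contains $\xi$, so we may set $t=\inf\{s\,|\,\xi\in D_s\}$. Then $\xi\in\partial D_t$, and $t$ corresponds to a regular element $\tau$ with $x\in W_\tau$. The point $\xi$ is not an endpoint of $c_\tau$, because $\xi\in\Omega$. It lies in $D_s$ for values $s>t$ arbitrarily close to $t$, so \eqref{ode} forces $\xi\in g_\tau(J_\tau)$. Thus $\Xi(Z_x)$ has full measure, and the area formula completes the proof of (1).

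For (2), we compute the Jacobian of $\Xi$ in the visual metric of $P_\mu(y)=\bar g_\tau(y)$. After applying $g_\tau^{-1}$, the circle $\Sp$ is a great circle and $\gamma$ is arc length along it. The rotation about $\ell_\tau$ moves $\eta$ perpendicularly to $\Sp$ with speed $\cos\gamma$. So the Jacobian is $\cos\gamma$.
\end{proof}

\begin{theorem}\label{round}
For every $L>0$, $\|\mu\|_L\le\pi+\frac\pi2L$.
\end{theorem}

\begin{proof}
It suffices to bound $i(\mu,\alpha)$ for a unit speed transverse geodesic $\alpha:[0,L]\to\Hp$ whose endpoints are not on atoms. Let $Z^+$ and $Z^-$ consist of those $(\tau,\eta)$ for which $\ell_\tau$ crosses $\alpha$, at $\alpha(s_\tau)$ say, and $N_\tau$ points forwards or backwards respectively. On $Z^+$ we have
$$p_\xi(\alpha(s_\tau))^2\le p_\xi(\alpha(0))^2+\int_0^{s_\tau}2\,|u\cdot\alpha'(s)|\;p_\xi(\alpha(s))^2\,ds,$$
and on $Z^-$ we have the same inequality with $\alpha(L)$ and $\int_{s_\tau}^L$.

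Integrate both against $m$ and add. By Proposition \ref{area}(2), the left sides give $4\,i(\mu,\alpha)$. By Proposition \ref{area}(1), each endpoint term gives at most $2\pi$. For fixed $s$, the pairs which contribute to the two integrals form disjoint subsets of $Z_{\alpha(s)}$. So by \eqref{avg} they contribute at most $2\pi\Avg 2|u\cdot\alpha'|=2\pi$. Hence $4\,i(\mu,\alpha)\le4\pi+2\pi L$.
\end{proof}

\section{An integral bound on bending}

We now prove a two-dimensional counterpart of Theorem \ref{round}. Given a locally Lipschitz field $T$ of symmetric bilinear forms on $\Hp$, set
$$c_T(u,v)=2T(u,v)-T(v^\perp,v^\perp)+\dv T\cdot v,\qquad M_T=\Avg\max_{|v|=1}c_T(u,v).$$
Here $v^\perp$ is $v$ rotated through a right angle, and $M_T$ is a function defined almost everywhere on $\Hp$.

\begin{theorem}\label{tensor}
Let $\Gamma$ be a discrete group of M\"obius transformations preserving $\Omega$. If $T$ is $\Gamma$-invariant and positive semidefinite, and $|T|+|\dv T|$ is integrable over $\Hp/\Gamma$, then
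$$\int_{\Hp/\Gamma}T(N,N)\,d\hm\le2\int_{\Hp/\Gamma}M_T\,dA.$$
\end{theorem}

To treat the points of $\Lambda=\rs-\Omega$ equivariantly, we use a theorem of Zimmer \cite[Corollary 4.3.7 and Proposition 4.3.9]{Zim}. It states that if $B$ is a closed amenable subgroup of a Lie group $G$, and a discrete subgroup $\Gamma$ of $G$ acts continuously on a compact metric space, then there is an almost everywhere defined, measurable, $\Gamma$-equivariant map from $G/B$ to the probability measures on that space. We take $G/B=\rs$ and let $\Gamma$ act on $\Sp=\partial\Hp$. This gives probability measures $\omega_\xi$ on $\Sp$, for almost every $\xi\in\rs$, with $\omega_{A\xi}=A_*\omega_\xi$ for $A\in\Gamma$.

\begin{proof}
For $\eta\in\Sp$, let $v=v_\eta$ be the unit vector field on $\Hp$ which points towards $\eta$. It satisfies $\nabla_Uv=-(U\cdot v^\perp)v^\perp$. So for every $\xi\in\rs$ and every compactly supported Lipschitz function $\chi\ge0$, we have almost everywhere
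\begin{equation}\label{div}
\dv\big(\chi\,p_\xi^2\,Tv\big)=p_\xi^2\,\big(\chi\,c_T(u,v)+T(v,\nabla\chi)\big).
\end{equation}

First let $(\tau,\eta)\in Z$ and $\xi=\Xi(\tau,\eta)$. The divergence theorem on $W_\tau$ gives
$$\int_{\ell_\tau}\chi\,p_\xi^2\,T(v,N_\tau)\,ds=\int_{W_\tau}p_\xi^2\,\big(\chi\,c_T(u,v)+T(v,\nabla\chi)\big)\,dA.$$
We integrate this against $m$. Along $\ell_\tau$ we have $v=\cos\gamma\,N_\tau+\sin\gamma\,N_\tau^\perp$, so $\int v\cos\gamma\,d\gamma=\frac\pi2N_\tau$. Since $d\tau$ projects to $2\mu$, Proposition \ref{area}(2) gives
\begin{equation}\label{omega}
\pi\int\chi\,T(N,N)\,d\hm=\int_{\Hp}\int_{Z_x}\big(\chi\,c_T(u,v)+T(v,\nabla\chi)\big)\,p_\xi(x)^2\,dm\;dA(x).
\end{equation}
Fubini's theorem applies because $\hm$ is locally finite and $\int_{Z_x}p_\xi(x)^2\,dm\le2\pi$.

Next let $\xi\in\Lambda$ and let $\eta$ be arbitrary. The integral of \eqref{div} over $\Hp$ vanishes. Integrating against $d\omega_\xi(\eta)\,d\sigma_o(\xi)$, we get
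\begin{equation}\label{lambda}
0=\int_{\Hp}\int_\Lambda\int_{\Sp}\big(\chi\,c_T(u,v)+T(v,\nabla\chi)\big)\,d\omega_\xi\,d\sigma_x\;dA(x).
\end{equation}

Add \eqref{omega} and \eqref{lambda}, and replace $c_T(u,v)$ by its maximum over $v$. By Proposition \ref{area}(1), the two inner integrals together become an integral over $\rs-D_x$ against $\sigma_x$. So \eqref{avg} yields
\begin{equation}\label{local}
\int\chi\,T(N,N)\,d\hm\le\int_{\Hp}\big(2\chi M_T+T(V,\nabla\chi)\big)\,dA,
\end{equation}
where
$$V(x)=\frac1\pi\int_{Z_x}v_\eta(x)\,p_\xi(x)^2\,dm+\frac1\pi\int_\Lambda\int_{\Sp}v_\eta(x)\,d\omega_\xi\,d\sigma_x .$$
The vector field $V$ is $\Gamma$-invariant and $|V|\le2$.

Take $\chi=\varphi\chi_n$ in \eqref{local}. The term containing $\nabla\varphi$ vanishes by invariance, and the term containing $\nabla\chi_n$ is at most $\frac2n\int_{\Hp/\Gamma}|T|\,dA$. Letting $n\to\infty$ completes the proof.
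\end{proof}

Taking $T$ to be the hyperbolic metric gives $M_T=2\Avg|u|-1=\frac\pi2-1$, and hence the following.

\begin{corollary}
If $\Hp/\Gamma$ has finite area, then the length of the bending lamination on $\Hp/\Gamma$ is at most $(\pi-2)\operatorname{Area}(\Hp/\Gamma)$.
\end{corollary}

For a convex cocompact hyperbolic $3$-manifold $M$ with incompressible boundary, this bounds the length of the bending lamination by $2\pi(\pi-2)|\chi(\partial M)|$. The bound of Bridgeman, Brock and Bromberg \cite{BBB} is $6\pi|\chi(\partial M)|$.

\section{Bending and quadratic differentials}

In this section and the next, $\Gamma$ is a discrete group of M\"obius transformations preserving $\Omega$. Let $Q_1(\Gamma)$ be the set of $\Gamma$-invariant holomorphic quadratic differentials $q$ on $\Hp$ with $\int_{\Hp/\Gamma}|q|=1$. Away from the zeros of $q$ we use natural coordinates, in which $q=(dX+i\,dY)^2$. We define $\psi\ge0$ by $|q|=\psi^2\,dA$. The forms $dX^2$ and $dY^2$ are globally defined and continuous, and their sum is $\psi^2$ times the hyperbolic metric.

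\begin{lemma}\label{gradient}
If $q\in Q_1(\Gamma)$, then $\int_{\Hp/\Gamma}|\nabla\psi|^2\,dA\le\frac12$.
\end{lemma}

\begin{proof}
Since $q$ is holomorphic and the curvature is $-1$, we have $\Delta\log\psi=-1$ away from the zeros of $q$. Hence $\Delta\psi^2=4|\nabla\psi|^2-2\psi^2$ there. Near a zero, $\psi^2$ is a smooth positive multiple of $|z|^k$ with $k\ge1$. So $|\nabla\psi|^2$ is locally integrable and the identity holds in the sense of distributions. Pairing it with $\chi_n^2$ and integrating over $\Hp/\Gamma$ gives
$$4\int\chi_n^2|\nabla\psi|^2=2\int\chi_n^2\psi^2-4\int\chi_n\psi\,\nabla\chi_n\cdot\nabla\psi\le2+\frac2n\Big(1+\int\chi_n^2|\nabla\psi|^2\Big).$$
Now let $n\to\infty$.
\end{proof}

Put $\delta(\theta)=\big(\cos^2\theta+\frac4{25}\sin^2\theta\big)^{1/2}$ and
$$I_0=\int_0^{\pi/2}\delta\,d\theta,\qquad I_1=\int_0^{\pi/2}\frac{\cos^2\theta}{\delta}\,d\theta,\qquad I_2=\int_0^{\pi/2}\frac{\sin^2\theta}{\delta}\,d\theta.$$
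We define
\begin{equation}\label{C0}
C_0=2I_0-\tfrac{17}{15}+\max\big(\tfrac{16}{25}I_1,\ \tfrac14I_2+\tfrac9{40}\big).
\end{equation}

\begin{theorem}\label{carleson}
If $q\in Q_1(\Gamma)$, then $\int_{\Hp/\Gamma}dX(N)^2\,d\hm\le C_0$.
\end{theorem}

\begin{proof}
We apply Theorem \ref{tensor} to
$$T=dX^2+\tfrac35\,dY^2=\tfrac45\,(dX^2+dY^2)+\tfrac15\re q,$$
which is locally Lipschitz and satisfies $T(N,N)\ge dX(N)^2$. The tensor $\re q$ is divergence free, because $q$ is holomorphic. So
$$\dv T=\tfrac45\nabla\psi^2=\tfrac85\psi^2w,\qquad\text{where } w=\nabla\psi/\psi.$$
By Lemma \ref{gradient}, $|T|+|\dv T|$ is integrable over $\Hp/\Gamma$.

Write vectors in the orthonormal frame parallel to $\partial_X,\partial_Y$. For $|v|=1$,
$$\psi^{-2}c_T(u,v)=\big(2u_1+\tfrac85w_1\big)v_1+\big(\tfrac65u_2+\tfrac85w_2\big)v_2-\tfrac25v_2^2-\tfrac35 .$$
Set
$$y=\tfrac25u_2+\tfrac35w_2\qquad\text{and}\qquad z=\big(2u_1+\tfrac85w_1,\ \tfrac45u_2+w_2\big).$$
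Then
\begin{equation}\label{square}
\psi^{-2}c_T(u,v)=z\cdot v+yv_2-\tfrac25v_2^2-\tfrac35\le|z|+\tfrac58y^2-\tfrac35 .
\end{equation}
Since $u_2$ is uniform on $[-1,1]$, we have $\Avg\frac58y^2=\frac1{30}+\frac9{40}w_2^2$.

To average $|z|$ we use Cauchy's formula
$$|z|=\frac14\int_0^{2\pi}|z_1\cos\theta+z_2\sin\theta|\,d\theta.$$
By Archimedes' theorem, $z_1\cos\theta+z_2\sin\theta=2\delta(\theta)s+t$, where $s$ is uniform on $[-1,1]$ and $t=\frac85w_1\cos\theta+w_2\sin\theta$. For $a>0$, the mean of $|as+t|$ is $(a^2+t^2)/2a$ if $|t|\le a$. Otherwise it is $|t|$, which is smaller than this expression. Therefore
$$\Avg|z|\le\frac14\int_0^{2\pi}\Big(\delta+\frac{t^2}{4\delta}\Big)d\theta=I_0+\tfrac{16}{25}I_1w_1^2+\tfrac14I_2w_2^2 .$$
Inserting the two averages in \eqref{square}, we find
$$M_T\le\big(I_0-\tfrac{17}{30}\big)\psi^2+\max\big(\tfrac{16}{25}I_1,\ \tfrac14I_2+\tfrac9{40}\big)|\nabla\psi|^2.$$
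By Lemma \ref{gradient}, $2\int_{\Hp/\Gamma}M_T\,dA\le C_0$, and Theorem \ref{tensor} gives the result.
\end{proof}

\begin{remark}
The simpler choice $T=dX^2+dY^2$ gives
$$M_T=\psi^2(2\Avg|u+w|-1)\le\big(\tfrac\pi2-1\big)\psi^2+\tfrac\pi4|\nabla\psi|^2.$$
This proves Theorem \ref{carleson} with $\frac{5\pi}4-2$ in place of $C_0$, and leads to $K_0\le\frac{5\pi}{4}-1<3$ with no numerical work.
\end{remark}

\section{Quasiconformal bounds}

We now convert Theorem \ref{carleson} into a bound on dilatation. Sullivan's theorem supplies a conformally natural quasiconformal map $f_0:\Omega\to\dome$ which extends by the identity on $\partial\Omega$. By \cite[Theorem 5.9]{EMM2}, any quasiconformal map with these boundary values is boundedly homotopic to the nearest point retraction.

Put $h_0=f_0^{-1}\circ P_\mu$. Let $\mathcal H(\Gamma)$ be the set of $\Gamma$-equivariant quasiconformal maps $h:\Hp\to\Omega$ such that $h^{-1}\circ h_0$ extends to the identity on $\Sp$. A quasiconformal self-map of $\Hp$ which is the identity on $\Sp$ moves points a bounded distance. So for each $h\in\mathcal H(\Gamma)$, the map $r\circ h$ is a bounded distance from the identity. Moreover $P_\mu\circ h^{-1}$ is a bounded distance from $f_0$, so it too extends by the identity on $\partial\Omega$.

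\begin{theorem}\label{qc}
The set $\mathcal H(\Gamma)$ contains a $(1+C_0)$-quasiconformal map.
\end{theorem}

We need two lemmas. The first bounds the energy of $r$; for closed surfaces compare \cite{Tan}. If $S$ is a field of nonnegative quadratic forms on $\Hp$, we write $\tr(r^*S)$ for the trace of $r^*S$ in a conformal metric on $\Omega$ times the area form of that metric. This does not depend on the metric.

\begin{lemma}\label{energy}
For every Borel field $S$ of nonnegative quadratic forms on $\Hp$,
$$\int_\Omega\tr(r^*S)\le\int_{\Hp}\tr S\,dA+\int S(N^\perp,N^\perp)\,d\hm.$$
\end{lemma}

\begin{proof}
Over each flat, $r$ is a conformal diffeomorphism, so the flats contribute equally to both sides. By countable additivity, we may therefore assume that $S$ vanishes off the leaves which cross a compact transversal $\alpha$.

Parameterize the pairs consisting of a point of $\alpha$ and a support disk at that point by $c$, the sum of arc length and bending. The point $x(c)$ and the bending parameter $t(c)$ are monotone Lipschitz functions of $c$. Let $C$ be the closed set of $c$ for which $x(c)$ lies on a leaf. For $c\in C$, let $y(c,s)$ be the point of this leaf at signed distance $s$ from $x(c)$.

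The line field of a geodesic lamination is Lipschitz, so $y$ is locally Lipschitz on $C\times\R$. Hence so is $z(c,s)=g_{t(c)}(y(c,s))$. The map $z$ is a bijection onto the preimage under $r$ of the leaves crossing $\alpha$, and $r\circ z=y$.

With $N$ pointing in the direction of $\alpha$, we have almost everywhere
$$\partial_sy=N^\perp\qquad\text{and}\qquad\partial_cy=aN+bN^\perp,\quad a\ge0.$$
The rotation in \eqref{ode}, acting on $\rs$, moves the points of the geodesic $\ell_\tau\subset\D$ with velocity $N$. Therefore, with $g=g_{t(c)}$,
$$dg^{-1}(\partial_sz)=N^\perp\qquad\text{and}\qquad dg^{-1}(\partial_cz)=(a+t')N+bN^\perp.$$
Thus, in the Poincar\'e metric of the support disk, $z$ has absolute Jacobian $a+t'$. Where this is positive, $dr$ sends the orthonormal frame $dg(N),dg(N^\perp)$ to $\frac a{a+t'}N,\ N^\perp$. By the area formula,
\begin{align*}
\int_\Omega\tr(r^*S)&=\iint_{a+t'>0}\Big(\frac{a^2}{a+t'}S(N,N)+(a+t')S(N^\perp,N^\perp)\Big)\,dc\,ds\\
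&\le\iint\big(a\tr S+t'S(N^\perp,N^\perp)\big)\,dc\,ds.
\end{align*}
On the leaves in question, $y$ carries $a\,dc\,ds$ to $dA$ and $t'\,dc\,ds$ to $d\hm$. This proves the lemma.
\end{proof}

The second lemma is the length estimate behind the main inequality of Reich and Strebel \cite{RS}. We include a proof because our map is not a homeomorphism.

\begin{lemma}\label{length}
Let $q\in Q_1(\Gamma)$. Let $F:\Hp\to\Hp$ be a continuous $\Gamma$-equivariant map in $W^{1,2}_{\rm loc}$ which moves every point a distance at most $R$. Then
$$\int_{\Hp/\Gamma}|dY(\partial_YF)|\,dX\,dY\ge1.$$
\end{lemma}

\begin{proof}
Let $d_Y(x,x')$ be the infimum of $\int|dY|$ over paths in $\Hp$ from $x$ to $x'$. Let $\beta$ be a vertical trajectory of $q$, parameterized by $Y$. Since $q$ is holomorphic and $\Hp$ is simply connected, $d_Y(\beta(s),\beta(s'))=|s-s'|$; see \cite{Str}. Hence the function
$$Y_\beta(x)=\tfrac12\inf_s\big(s+d_Y(\beta(s),x)\big)+\tfrac12\sup_s\big(s-d_Y(\beta(s),x)\big)$$
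is $1$-Lipschitz for $d_Y$ and satisfies $Y_\beta(\beta(s))=s$. Under a change of parameter $s\mapsto\pm s+s_0$, it transforms in the same way as $s$.

For $x\in\beta$, set $\lambda(x)=Y_\beta(F(x))-Y_\beta(x)$. Then $\lambda\,\partial_Y$ is a well-defined, measurable, $\Gamma$-invariant vector field. On almost every trajectory, $\lambda$ is locally absolutely continuous and
\begin{equation}\label{lam}
|1+\partial_Y\lambda|\le|dY(\partial_YF)|.
\end{equation}
Also $|\lambda|\le R\psi^*$, where $\psi^*(x)$ is the maximum of $\psi$ on the closed ball $B(x,R)$. The mean value inequality for $|q|$ bounds $\psi^*(x)^2$ by a constant times $\int_{B(x,R+1)}\psi^2\,dA$. So $\psi^*$ is square integrable over $\Hp/\Gamma$.

Let $0\le\chi\le1$ be an invariant Lipschitz function whose support is compact modulo $\Gamma$ and avoids the zeros of $q$. Multiply \eqref{lam} by $\chi$ and integrate by parts in natural coordinates. With all integrals taken over $\Hp/\Gamma$, we obtain
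$$\int|dY(\partial_YF)|\,dX\,dY\ge\int(\chi-\lambda\,\partial_Y\chi)\,dX\,dY\ge\int\chi\,|q|-R\int|\nabla\chi|\,\psi\psi^*\,dA.$$
Take for $\chi$ the function $\chi_n$, cut off linearly in the $\epsilon$-neighborhoods of the zeros of $q$. This cutoff changes the right side by $O(\epsilon)$. Letting $\epsilon\to0$ and then $n\to\infty$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qc}]
By compactness, $\mathcal H(\Gamma)$ contains a map $h$ of least dilatation $K$. Let $\nu$ be its Beltrami coefficient and put $k=\|\nu\|_\infty$. We may assume that $k>0$. The Hamilton--Krushkal theorem (see \cite{Ham} and \cite[Chapter 6]{Gar}) states that, for a map which is extremal among equivariant maps with its boundary values, there are $q_n\in Q_1(\Gamma)$ with
$$\re\int_{\Hp/\Gamma}\nu q_n\to k.$$

Let $q\in Q_1(\Gamma)$. Apply Lemma \ref{energy} to $S=\varphi\,dY^2$, and note that $dY(N^\perp)^2=dX(N)^2$. With Theorem \ref{carleson}, this gives
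$$\int_{\Omega/\Gamma}\tr(r^*dY^2)\le1+\int_{\Hp/\Gamma}dX(N)^2\,d\hm\le1+C_0.$$

Now apply Lemma \ref{length} to $F=r\circ h$. In any conformal metric on $\Omega$ we have, almost everywhere,
$$|dY(\partial_YF)|\le\big(|r^*dY|\circ h\big)\,|\partial_Yh|\qquad\text{and}\qquad\frac{|\partial_Yh|^2}{\operatorname{Jac}h}=\frac{\big|1-\nu q/|q|\big|^2}{1-|\nu|^2},$$
where the Jacobian is taken with respect to $dX\,dY$. The Cauchy--Schwarz inequality and the change of variables by $h$ give
\begin{equation}\label{cs}
1\le(1+C_0)\int_{\Hp/\Gamma}\frac{\big|1-\nu q/|q|\big|^2}{1-|\nu|^2}\,|q|.
\end{equation}
For $q=q_n$ we have
$$\int_{\Hp/\Gamma}\frac{\big|1-\nu q_n/|q_n|\big|^2}{1-|\nu|^2}\,|q_n|\le\frac{1+k^2-2\re\int\nu q_n}{1-k^2}\longrightarrow\frac{1-k}{1+k}=\frac1K .$$
So \eqref{cs} yields $K\le1+C_0$.
\end{proof}

\section{Derivation of main theorem}

Let $G$ be the group of all M\"obius transformations preserving $\Omega$. It remains to allow for the possibility that $G$ is not discrete, and to evaluate $C_0$.

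If $G$ is discrete, Theorem \ref{qc} with $\Gamma=G$ gives a map $h$, and $f=P_\mu\circ h^{-1}$ is conformally natural, $(1+C_0)$-quasiconformal and extends by the identity on $\partial\Omega$.

Otherwise $G$ acts on $\Hp$ as a closed subgroup of $\mathrm{PSL}_2(\R)$ of positive dimension which preserves $\mu\ne0$. It contains no elliptic one-parameter subgroup, since a small rotation moves any leaf to a geodesic crossing it. Suppose that it contains a parabolic one-parameter subgroup, say the horizontal translations of the upper half-plane. Then all leaves are vertical and $\mu$ is a positive multiple of $dx$. This makes $\|\mu\|_1$ infinite, contrary to Theorem \ref{round}.

So the identity component of $G$ is the group of translations along a geodesic, and it has index at most two in $G$. Hence $G$ is the closure of an increasing union of discrete subgroups $\Gamma_n$, each cyclic or infinite dihedral. Theorem \ref{qc} gives $(1+C_0)$-quasiconformal maps $h_n\in\mathcal H(\Gamma_n)$, all with the same boundary values. A subsequence converges to a $(1+C_0)$-quasiconformal map $h$ with these boundary values. The limit is equivariant under every $\Gamma_n$, and therefore under $G$. Again $f=P_\mu\circ h^{-1}$ has the required properties.

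Finally, let $\mathsf K$ and $\mathsf E$ be the complete elliptic integrals with squared modulus $\frac{21}{25}$. Then
$$I_0=\mathsf E,\qquad I_1=\frac{25\,\mathsf E-4\,\mathsf K}{21},\qquad I_2=\frac{25\,(\mathsf K-\mathsf E)}{21}.$$
Three steps of the arithmetic-geometric mean, starting from $1$ and $\frac25$, give
$$\mathsf K=2.35926\ldots\qquad\text{and}\qquad\mathsf E=1.15065\ldots.$$
Thus $I_0<1.1507$, $I_1<0.9205$ and $I_2<1.4389$. Both entries of the maximum in \eqref{C0} are then less than $0.5892$, so
$$1+C_0<1+2.3014-1.1333+0.5892<2.7574 .$$
This completes the proof of Theorem \ref{main}. \qed

\end{document}
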